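\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D(S)}
\newcommand{\CC}{\mathcal{CC}(S)}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\ep}{\epsilon}
\newcommand{\bd}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\setminus}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\re}{\mathrm{Re}\,}

\title{Bumping of real and complex hyperbolic disc bundles\\ with different Euler numbers}
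\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Euler number of a hyperbolic disc bundle over a closed surface is not an invariant of the connected components of the space of discrete faithful representations. For both $\SO_0(4,1)$ and $\PU(2,1)$, and for every large genus, the Fuchsian component of the space of convex cocompact representations bumps components which uniformize other disc bundles. The Euler number can jump by any even amount up to a fixed multiple of the genus. In the real hyperbolic case we also obtain a path of discrete faithful representations from a Fuchsian group to a nontrivial bundle.
\end{abstract}

\section{Introduction}

A basic problem about spaces of discrete groups is to decide which topological features of the quotient manifolds survive algebraic limits. In dimension three, Anderson and Canary \cite{AC} discovered that the homeomorphism type does not always survive: components of the interior of a deformation space which uniformize different manifolds can {\it bump}, that is, have intersecting closures. This cannot happen for the fundamental group of a closed orientable surface $S$, since all of its discrete faithful representations uniformize $S\times\R$ \cite{Bo}, although the deformation space does bump itself \cite{Mc}.

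In dimension four a surface group is the fundamental group of many hyperbolic manifolds. Gromov, Lawson and Thurston \cite{GLT}, Kuiper \cite{Ku} and Kapovich \cite{Ka} constructed real hyperbolic structures on nontrivial disc bundles over $S$. Complex hyperbolic structures on many disc bundles were constructed in \cite{GKL} and \cite{AGG}. The Euler number of the bundle is constant on each component of the space of convex cocompact representations, and it is the usual means of telling these components apart.

The question considered in this paper is whether the Euler number also separates the closures of the components. Belegradek \cite{Be} proved that intersection numbers stay bounded along an algebraically convergent sequence. Maloni and Pozzetti \cite{MP} extended J{\o}rgensen's non-strongly convergent sequences to cyclic and free subgroups of $\SO_0(n,1)$ and $\mathrm{SU}(n,1)$, with a view to carrying their three-dimensional applications, such as bumping, over to these groups. As far as we know, the question has remained undecided in both four-dimensional geometries. We answer it in the negative in both.

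To state the results we fix some notation. Let $X$ be real hyperbolic $4$-space or the complex hyperbolic plane, and let $G$ be $\SO_0(4,1)$ or $\PU(2,1)$ accordingly. Let $S$ be a closed oriented surface of genus $g\ge2$ and put $\pi=\pi_1(S)$. We denote by
$$
\CC\subset\D\subset\Hom(\pi,G)
$$
the sets of convex cocompact and of discrete faithful representations. For $\rho\in\CC$, let $M_\rho$ be the compact manifold obtained by adding the ideal boundary to $X/\rho(\pi)$, and let $e(\rho)$ be the self-intersection number of a generator of $H_2(M_\rho)\cong\Z$. If $M_\rho$ is a disc bundle over $S$, this is its Euler number.

A representation is {\it Fuchsian} if it is discrete, faithful and conjugate into the standard subgroup $\SO_0(2,1)$ of $G$. All Fuchsian representations lie in one component $\F$ of $\CC$. On $\F$ the manifold $M_\rho$ is a disc bundle with Euler number $e_\F$, where $e_\F=0$ in the real case and $e_\F=2g-2$ in the complex case. (We use the complex orientation; see \cite{Bt} for this sign.)

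\begin{thm}\label{main}
There is a constant $0<c<1$ with the following property. Let $G$ be $\SO_0(4,1)$ or $\PU(2,1)$, and let $k$ be an integer with $1\le k\le c(g-1)$. Then there is a component $\mathcal C$ of $\CC$ such that:
\begin{enumerate}
\item for every $\rho\in\mathcal C$, the manifold $M_\rho$ is a disc bundle over $S$ and $|e(\rho)-e_\F|=2k$;
\item the closures of $\F$ and $\mathcal C$ intersect.
\end{enumerate}
\end{thm}

The number $|e(\rho)|$ is a homeomorphism invariant. Hence the connected component of $\D$ containing the Fuchsian representations contains more than $c(g-1)$ pairwise non-homeomorphic convex cocompact disc bundles. The jump is necessarily even, because the parity of $e$ is constant on components of $\Hom(\pi,G)$. In the real case parity is the only obstruction in our range, even if we ask for a path.

\begin{thm}\label{path}
Let $G=\SO_0(4,1)$ and let $e$ be an integer with $|e|\le2c(g-1)$. There is a path in $\D$ from a Fuchsian representation to a convex cocompact representation uniformizing the disc bundle of Euler number $e$ if and only if $e$ is even. The path can be chosen to be convex cocompact except at one point.
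\end{thm}

\begin{rem}
Euler numbers have been used to separate components of the space of discrete faithful representations; see for instance \cite[\S3.3]{AGG}. Theorem \ref{main} shows that this kind of argument must be confined to convex cocompact representations. We do not estimate $c$, so our results say nothing about small genus. We also do not know whether the analogue of Theorem \ref{path} holds for $\PU(2,1)$.
\end{rem}

The proof combines three known ideas. The first is that a sequence of loxodromic cyclic groups can converge geometrically to a parabolic group of rank two \cite{Jo,MP}. The second is to change the marking by high powers of a Dehn twist, so that the extra parabolic element enters the algebraic limit. This goes back to Kerckhoff and Thurston \cite{KT} and to \cite{AC}, and we use it in the form given by Ito \cite[\S4]{It}. The third is that in dimension four the Euler number is a linking number at infinity \cite{GLT,Ku}. Discreteness is proved by perturbing and gluing geometric structures, as in Thurston's Dehn filling theorem \cite{Th}; see \cite{Sc,We} for versions of that theorem in other geometries.

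Here is an outline of the argument. We pinch a curve $\gamma$ on a Fuchsian surface of genus two in such a way that, near the new parabolic fixed point, the two sides of $\gamma$ follow two parallel lines. We then deform the parabolic element into a screw motion with angle $2\pi k/m$. (Deformations of this type appear in \cite{FK,Ki}.) The two lines wind into a double helix. On an $m$-fold cover the holonomy of $\gamma$ is a pure translation, and we obtain a representation $\rho^+$. Bending $\rho^+$ by a long translation $T$ pulls the two strands apart and gives a representation $\rho^-$. If the parabolic element is perturbed into a dilation, then $\rho^+$ and $\rho^-$ become disc bundles whose Euler numbers differ by twice the linking number $k$ of the strands. On the other hand, $\rho^+$ is a limit of representations $\rho_n\in\F$ with $\rho_n(\gamma)^n\to T$. Twisting $\rho_n$ along $\gamma$ $n$ times gives a sequence in $\F$ that converges to $\rho^-$.

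Section 2 contains notation and standard facts. In Section 3 we study the one-parameter groups through which the parabolic element will be perturbed. In Section 4 we give a criterion for convex cocompactness and prove that it is stable. Theorem \ref{main} is proved in Section 5, and Theorem \ref{path} in Section 6.

\section{Preliminaries}

\subsection{The two hyperbolic spaces}

Put $\kappa=0$ in the real case and $\kappa=1$ in the complex case. In the projective model, $\ov X=X\cup\bd X$ is a closed ball on which $G$ acts smoothly. We use horospherical coordinates
$$
X^*=\ov X\sm\{\infty\}=\{(z,v,u)\in\C\times\R\times[0,\infty)\};
$$
see \cite{Go2}. When $\kappa=0$, the coordinate $u$ is the square of the usual height in the upper half-space. The boundary $\{u=0\}$ is a group with identity $o=(0,0)$ and product
$$
(z,v)(z',v')=(z+z',\,v+v'+2\kappa\,\im(z\ov{z'})).
$$
The stabilizer $P$ of $\infty$ in $G$ acts on this group by similarities of the Euclidean metric ($\kappa=0$) or the Cygan metric ($\kappa=1$). A similarity of ratio $r$ multiplies $u$ by $r^2$, and it is loxodromic if $r\ne1$.

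We regard elements of the Lie algebra $\mathfrak p$ of $P$ as vector fields on $\C\times\R$. The following four will be used constantly:
$$
\begin{array}{llll}
Y: & \dot z=1,\ \ \dot v=-2\kappa\,\im z; &\qquad Z: & \dot z=0,\ \ \dot v=1;\\
J: & \dot z=iz,\ \ \dot v=0; &\qquad E: & \dot z=z,\ \ \dot v=(1+\kappa)v.
\end{array}
$$
They generate horizontal translations, vertical translations, rotations and dilations. We write $R_\phi=\exp(\phi J)$.

Let $\Pi=\{\im z=v=0,\ u>0\}$. It is a totally geodesic real plane with ideal boundary $\ell\cup\{\infty\}$, where $\ell$ is the real axis. Let $G_0\cong\SO_0(2,1)$ be the standard subgroup preserving $\Pi$; it contains the flows of $Y$ and $E$. Define an involution $\iota\in P$ by $\iota(z,v)=(-\ov z,-v)$ if $\kappa=0$ and by $\iota=R_\pi$ if $\kappa=1$. It acts on $\Pi$ as a reflection, and $G_0\cup G_0\iota$ is a subgroup of $G$ which restricts isomorphically onto $\mathrm{Isom}(\Pi)$.

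The group $G_0$ acts properly on $\ov X\sm\bd\Pi$, and the closure of the plane orthogonal to $\Pi$ at a point is a slice for this action. So the orthogonal projection extends to a smooth bundle of closed discs
$$
\mathrm{pr}:\ov X\sm\bd\Pi\to\Pi,
$$
which is equivariant under $G_0\cup G_0\iota$.

\subsection{Spaces of representations}

A discrete faithful representation $\rho$ with domain of discontinuity $\Omega\subset\bd X$ is convex cocompact if and only if $M_\rho=(X\cup\Omega)/\rho(\pi)$ is compact \cite{Bow}. The set $\D$ is closed in $\Hom(\pi,G)$; see \cite[\S9]{Be}. By the Ehresmann--Thurston principle \cite{Th,CEG}, the set $\CC$ is open, and the oriented manifold $M_\rho$ is constant on its components. These components are path connected, since $\Hom(\pi,G)$ is semialgebraic.

The Fuchsian representations form a connected set, because $G$ is connected and conjugation by $\iota$ exchanges the two Teichm\"uller components of $\Hom(\pi,G_0)$. It follows that $\F$ is invariant under conjugation and under precomposition with automorphisms of $\pi$. It also follows that restriction to a finite cover of $S$ takes $\F$ into the Fuchsian component of the cover.

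\subsection{Cutting and twisting along a curve}

Let $\gamma$ be an oriented non-separating simple closed curve on $S$. Let $F$ be the compact surface obtained by cutting along it, with boundary curves $\gamma_0,\gamma_1$ oriented like $\gamma$. Put $H=\pi_1(F)$. Then
$$
\pi=\langle H,\beta\mid\beta\gamma\beta^{-1}=\gamma'\rangle,
$$
where $\gamma,\gamma'\in H$ represent $\gamma_0,\gamma_1$. The Dehn twist $\tau$ is the automorphism of $\pi$ which is the identity on $H$ and sends $\beta$ to $\beta\gamma^{-1}$.

If $T\in G$ commutes with $\rho(\gamma)$, we define the {\it bent representation} $\rho^T$ by
$$
\rho^T|_H=\rho|_H,\qquad\rho^T(\beta)=\rho(\beta)T^{-1}.
$$
In particular,
\begin{equation}\label{twist}
\rho\circ\tau^n=\rho^{T}\quad\text{for }T=\rho(\gamma)^n.
\end{equation}

We say that $\rho$ is {\it flexible} if there is a one-holed torus in $F$ whose fundamental group has image with discrete centralizer in $G$. This is an open condition.

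\begin{lem}\label{flex}
A flexible representation $\rho$ has arbitrarily small neighborhoods of the form $\mathcal O\times(\text{ball})$, where $\mathcal O$ is a neighborhood of $\rho(\gamma)$ in $G$ and the first coordinate is $\rho'\mapsto\rho'(\gamma)$.
\end{lem}

\begin{proof}
Complete $\gamma$ and generators $\alpha,\alpha'$ of the one-holed torus to a standard generating set of $\pi$. The defining relation says that $[\alpha,\alpha']$ equals a word in the other generators. In a semisimple Lie group, the commutator map is a submersion at every pair with discrete centralizer \cite{Go1}. By the implicit function theorem, $\Hom(\pi,G)$ is therefore a manifold near $\rho$, and evaluation on $\gamma$ is a submersion.
\end{proof}

\section{Limits of one-parameter groups}

In this section we introduce three families in $\mathfrak p$ and show that their flows do not return to a given compact set.

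For $\ep\ge0$ put $Y_\ep=Y+\ep E$, and define $Z_\ep\in\mathfrak p$ by
$$
\begin{array}{ll}
\dot\zeta=i(1+\ep\zeta)\ \text{ for }\zeta=\re z+iv,\quad\im\dot z=0&(\kappa=0),\\[2pt]
\dot z=\tfrac{i\ep}{2}(1+\ep z),\quad\dot v=1+\ep\,\re z&(\kappa=1).
\end{array}
$$
Thus $Y_0=Y$ and $Z_0=Z$. For $\ep>0$, the field $Y_\ep$ generates the dilations centered at $(-1/\ep,0)$, and $Z_\ep$ generates the rotations about a line through this point. Hence $Y_\ep$ and $Z_\ep$ commute. The period of the rotation is
$$
\nu(\ep)=2\pi/\ep\quad(\kappa=0),\qquad\nu(\ep)=4\pi/\ep^2\quad(\kappa=1),
$$
and we put $\nu(0)=\infty$. The half-turn $\exp(\frac12\nu(\ep)Z_\ep)$ is the conjugate of $\iota$ by $\exp(-Y/\ep)$, so it lies in $G_0\iota$.

For $\theta,s,\ep\ge0$ and a constant $w>0$, put
\begin{align*}
\xi_{\theta,s}&=Y-\theta J+sE+(1-\kappa)\sqrt\theta\,Z,\\
\eta_{\ep,s}&=Z_\ep+\frac{w}{\nu(\ep)}Y_\ep+sE.
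\end{align*}
The element $\exp\xi_{\theta,s}$ is loxodromic if $s>0$, and $\exp\eta_{\ep,s}$ is loxodromic if $(\ep,s)\ne(0,0)$. Note that $\xi_{0,s}=Y_s$, that $\eta_{0,s}=Z+sE$, and that
\begin{equation}\label{power}
\exp(\nu(\ep)\,\eta_{\ep,0})=\exp(wY_\ep)\longrightarrow\exp(wY)\qquad(\ep\to0).
\end{equation}

\begin{defn}
Let $Q\subset X^*$ be compact. A set $\Xi\subset\mathfrak p$ {\it leaves $Q$ at $\xi$} if, whenever $\xi_n\in\Xi$ tends to $\xi$ and $t_n\in\R$ satisfies $|t_n|\to\infty$, we have $\exp(t_n\xi_n)Q\cap Q=\emptyset$ for all large $n$.
\end{defn}

\begin{lem}\label{escape}
Let $Q\subset X^*$ be compact.
\begin{enumerate}
\item There are $L,\ep_0>0$ such that $\exp(yY_\ep+lZ_\ep)Q\cap Q=\emptyset$ whenever $0\le\ep\le\ep_0$, $y\in\R$ and $L\le l\le\nu(\ep)/2$.
\item The family $\{\xi_{\theta,s}\}$ leaves $Q$ at $Y$.
\item If $w$ is large enough in terms of $Q$, then the family $\{\eta_{\ep,s}\}$ leaves $Q$ at $Z$. The subfamily $\{\eta_{0,s}\}$, which does not involve $w$, always does.
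\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $p\in P$ satisfies $pQ\cap Q\ne\emptyset$. Replacing $p$ by its inverse, we may assume that its ratio is at most $1$. The triangle inequality then bounds the distance from $o$ to $p(o)$. So the Euclidean norm of $p(o)$ is at most a constant $C=C(Q)$. In each case we assume that a sequence of such elements exists and derive a contradiction. We omit the index $n$, and quotients with vanishing denominator are understood as limits.

We will use the following observation. Suppose that $\mu\to0$ in $\C$, that $t\to-\infty$, and that $(e^{\mu t}-1)/\mu$ is bounded. Then
\begin{equation}\label{wind}
t\,\re\mu\to0,\qquad|t\,\im\mu|\ge\pi\quad\text{eventually}.
\end{equation}
Indeed $e^{\mu t}\to1$, so the distance from $\mu t$ to $2\pi i\Z$ tends to zero. No subsequence of $\mu t$ tends to $0$, since along it $(e^{\mu t}-1)/\mu$ would be asymptotic to $t$.

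(1) Here $\ep\to0$, $|l|\to\infty$ and $|l|\le\nu(\ep)/2$. If $\ep=0$, the image of $o$ is $(y,l)$. Otherwise it is
$$
\zeta=\frac{e^{\ep(y+il)}-1}{\ep}\quad(\kappa=0),\qquad
(z,v)=\Bigl(\frac{e^{\ep y+i\phi}-1}{\ep},\ \frac{2e^{\ep y}\sin\phi}{\ep^2}\Bigr)\quad(\kappa=1),
$$
where $\phi=\ep^2l/2$. The rotation angle $\ep l$ or $\phi$ lies in $[-\pi,\pi]$. Boundedness therefore forces this angle and $\ep y$ to tend to zero. But then $\zeta\sim y+il$ or $v\sim l$, which is unbounded.

(2) Put $\mu=s-i\theta$. The orbit of $o$ under $\xi_{\theta,s}$ has $z(t)=(e^{\mu t}-1)/\mu$ and
$$
v(t)=\sqrt\theta\,\frac{e^{st}-1}{s}\quad(\kappa=0),\qquad
v(t)=\frac1{|\mu|^2}\Bigl(\theta\,\frac{e^{2st}-1}{s}-2e^{st}\sin\theta t\Bigr)\quad(\kappa=1).
$$
Let $\mu\to0$ and $t\to-\infty$ with $z(t)$ bounded. By \eqref{wind}, $st\to0$ and $\theta|t|\ge\pi$. If $\kappa=0$, then $|v(t)|\sim\sqrt\theta\,|t|\ge\pi/\sqrt\theta$. If $\kappa=1$, then $|\mu|^2|v(t)|\ge2\pi-2-o(1)$. In both cases $v(t)$ is unbounded.

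(3) Here $(\ep,s)\to(0,0)$ and $t\to-\infty$. Put $y=w/\nu(\ep)$, and let $\lambda=\ep y+s$ be the rate of dilation.

Suppose first that $\kappa=0$. The orbit of $o$ is $\zeta(t)=(i+y)(e^{\mu t}-1)/\mu$ with $\mu=\lambda+i\ep$. By \eqref{wind} we have $\lambda t\to0$ and $\ep|t|\ge\pi$. In particular $\ep>0$ and $|\mu|\le2\ep$. Then
$$
\lambda|t|\le2(1-e^{\lambda t})\le2|e^{\mu t}-1|\le4C\ep,
$$
so $\lambda\le4C\ep^2/\pi$. Since $\lambda\ge w\ep^2/2\pi$, this is impossible for $w>8C$.

Now suppose that $\kappa=1$. Put $\omega=y+i\ep/2$ and $\mu=\lambda+i\ep^2/2$. Eventually $\ep/2\le|\omega|\le\ep$. The field $\eta_{\ep,s}$ is
$$
\dot z=\omega+\mu z,\qquad\dot v=1+2\lambda v+2\,\im(\omega\ov z),
$$
so the orbit of $o$ is
$$
z(t)=\omega\,\frac{e^{\mu t}-1}{\mu},\qquad
v(t)=-\int_t^0e^{2\lambda(t-t')}\bigl(1+2\,\im(\omega\ov{z(t')})\bigr)\,dt'.
$$
If $|\omega z(t')|\le1/4$ on $[t,0]$, which is always so when $\ep=0$, then $|v(t)|\ge(1-e^{2\lambda t})/4\lambda\to\infty$. So we may assume that $|\omega z(t')|>1/4$ for some $t'\in[t,0]$. Since $|z(t')|\le2|\omega|/|\mu|$ and $|z(t')|\le|\omega t|$, we get
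$$
|\mu|<8\ep^2,\qquad|t|>1/(4\ep^2).
$$
From $|z(t)|\le C$ we obtain $1-e^{\lambda t}\le C|\mu|/|\omega|\le16C\ep$. Hence $\lambda|t|\le32C\ep$, and $\lambda\le128C\ep^3$. Since $\lambda\ge w\ep^3/4\pi$, this is impossible for $w>512\pi C$.
\end{proof}

\section{Tube systems}

We keep the notation of Section 2.3. Let $\wt\gamma_0,\wt\gamma_1$ be the boundary lines of the universal cover $\wt F$ stabilized by $\gamma,\gamma'$. We parametrize them by $\R$ so that these elements act by $t\mapsto t+1$.

Let $B=\{x\in\R^3:|x|\le1,\ x_3\ge0\}$ be the half-ball, with {\it dome} $\Delta=B\cap\{|x|=1\}$ and {\it base} $B\cap\{x_3=0\}$. Let $K\to F$ be an orientable smooth bundle of closed discs, together with identifications of its restrictions to $\gamma_0,\gamma_1$ with $\gamma_i\times\Delta$. These two solid tori are the {\it walls} of $K$. We write $\wt K\to\wt F$ for the pulled back bundle.

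A smooth immersion of $\wt K$ or $\R\times B$ into $\ov X$ is called a {\it developing map} if the preimage of $\bd X$ is the boundary circle bundle of $\wt K$, or the product of $\R$ with the base of $B$, respectively.

\begin{defn}
A {\it tube system} on $K$ for $\rho\in\Hom(\pi,G)$ is a triple of developing maps $D:\wt K\to\ov X$ and $j_0,j_1:\R\times B\to\ov X$ with the following properties:
\begin{enumerate}
\item[(T1)] $D$ is $\rho|_H$-equivariant, and $j_i(t+1,x)=\rho(\gamma)j_i(t,x)$;
\item[(T2)] on $\R\times\Delta$, the maps $j_0$ and $\rho(\beta)j_1$ agree with the restrictions of $D$ to $\wt\gamma_0\times\Delta$ and $\wt\gamma_1\times\Delta$, and they lie on the same side of these walls as $D$ does;
\item[(T3)] $j_0$ and $j_1$ are injective and have disjoint images.
\end{enumerate}
We call $j_0$ and $j_1$ the {\it tubes}.
\end{defn}

If $T$ commutes with $\rho(\gamma)$, then $(D,j_0,Tj_1)$ satisfies (T1) and (T2) for $\rho^T$. So it is a tube system for $\rho^T$ as soon as $j_0$ and $Tj_1$ have disjoint images.

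\subsection{Gluing}

For a loxodromic element $a$, let $W_a=(\ov X\sm\mathrm{Fix}(a))/\langle a\rangle$. This is a compact manifold with fundamental group $\langle a\rangle$.

\begin{prop}\label{glue}
Suppose that $\rho$ has a tube system on $K$ and that $a=\rho(\gamma)$ is loxodromic. Then $\rho$ is convex cocompact. The tubes descend to disjoint embeddings of $S^1\times B$ into $W_a$, and $M_\rho$ is obtained by gluing $K$ to the closure $A$ of their complement along the walls.
\end{prop}

\begin{proof}
By (T1) and (T3) the tubes avoid the fixed points of $a$ and descend to disjoint embeddings. Since $B$ deformation retracts to its dome, $A$ is a deformation retract of $W_a$. Its universal cover is therefore its preimage in $\ov X$.

Let $M=K\cup A$. By (T2), $K$ and $A$ develop onto opposite sides of each wall. So $D$ and the inclusion $\wt A\subset\ov X$ give $M$ an atlas with values in $\ov X$ and transition maps in $G$. In this atlas $\bd M$ corresponds to $\bd X$. By van Kampen's theorem $\pi_1(M)=\pi$, and the holonomy is $\rho$.

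The interior of $M$ inherits a metric locally isometric to $X$, and this metric is complete. Indeed, $M$ is covered by finitely many charts, and a unit ball of $X$ whose center is close to $\bd X$ has small diameter in $\ov X$. Hence there is $r>0$ such that the closed $r$-ball about every interior point is compact.

The developing map $\wt M\to\ov X$ thus restricts to an isometry from the interior onto $X$, and $\rho$ is discrete and faithful. Being a local homeomorphism which is injective on the interior, the developing map is an open embedding. So $M$ is a compact open subset of the connected manifold $(X\cup\Omega)/\rho(\pi)$, and the two are equal.
\end{proof}

\subsection{Stability}

\begin{prop}\label{stable}
Let $(D,j_0,j_1)$ be a tube system on $K$ for $\rho$, with tubes in $X^*$, and suppose that $\rho(\gamma)=\exp\xi$ with $\xi\in\mathfrak p$. Let $Q\subset X^*$ be a compact neighborhood of $j_0([0,1]\times B)\cup j_1([0,1]\times B)$, and suppose that $\Xi\subset\mathfrak p$ leaves $Q$ at $\xi$.

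If $\xi'\in\Xi$ is close enough to $\xi$, and $\rho'$ is close enough to $\rho$ and satisfies $\rho'(\gamma)=\exp\xi'$, then $\rho'$ has a tube system on $K$ with tubes
\begin{equation}\label{newtube}
j_i'(t,x)=\exp(t\xi')\exp(-t\xi)\,j_i(t,x).
\end{equation}
\end{prop}

\begin{proof}
It suffices to treat sequences $\rho_n\to\rho$ and $\xi_n\to\xi$ with $\xi_n\in\Xi$ and $\rho_n(\gamma)=\exp\xi_n$. Let $j_i^n$ be given by \eqref{newtube}.

For large $n$ there are smooth maps $f_n:\wt F\to G$, tending to $1$ smoothly on compact sets, such that
$$
f_n(hp)=\rho_n(h)f_n(p)\rho(h)^{-1}\qquad(h\in H)
$$
and
\begin{align*}
f_n(\wt\gamma_0(t))&=\exp(t\xi_n)\exp(-t\xi),\\
f_n(\wt\gamma_1(t))&=\rho_n(\beta)\exp(t\xi_n)\exp(-t\xi)\rho(\beta)^{-1}.
\end{align*}
To see this, note that such maps exist over a collar of $\bd F$, by these formulas, and over any disc in $F$. Two local choices $f,f'$ can be patched by $f\exp(\chi\log(f^{-1}f'))$, where $\chi$ is a cut-off function on $F$. Finitely many patchings give $f_n$.

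For $p\in\wt K$ lying over $\bar p\in\wt F$, put $D_n(p)=f_n(\bar p)D(p)$. Then $(D_n,j_0^n,j_1^n)$ converges smoothly to $(D,j_0,j_1)$ on compact sets. For large $n$ it consists of developing maps and satisfies (T1) and (T2) for $\rho_n$.

It remains to check (T3). Write $j$ and $j^n$ for the maps defined by the two tubes on the disjoint union of two copies of $\R\times B$. Suppose that $j^n(p_n)=j^n(p_n')$ with $p_n\ne p_n'$ for infinitely many $n$. By (T1) we may assume that the $t$-coordinate of $p_n$ lies in $[0,1]$. If $l_n$ is the integer part of the $t$-coordinate of $p_n'$, then $\exp(l_n\xi_n)Q$ meets $Q$ for large $n$. So $l_n$ is bounded. Passing to a subsequence, $p_n\to p$ and $p_n'\to p'$ with $j(p)=j(p')$, whence $p=p'$. But $j^n$ converges in $C^1$ to the immersion $j$, so it is injective on a fixed neighborhood of $p$ for large $n$. This is a contradiction.
\end{proof}

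\section{Bumping of the Fuchsian component}

In this section we prove Theorem \ref{main}. The first two subsections take place on a surface of genus two, whose fundamental group we write as
$$
\langle\gamma,\beta,\alpha,\alpha'\mid[\gamma,\beta][\alpha,\alpha']=1\rangle.
$$
Then $H$ is generated by $\gamma,\gamma',\alpha,\alpha'$, with the single relation $\gamma\gamma'^{-1}[\alpha,\alpha']=1$.

\subsection{A cusp on the boundary of $\F$}

\begin{lem}\label{cusp}
In genus two there is a continuous family $\rho_s$, defined for small $s\ge0$, with the following properties:
\begin{enumerate}
\item $\rho_s(\gamma)=\exp Y_s$, $\rho_s(H)\subset G_0$, and $\rho_0|_H$ is discrete and faithful;
\item $\rho_s\in\F$ for $s>0$;
\item $\rho_0$ has a tube system in which $j_i(t,x)=\exp(tY)j_i(0,x)$ and $j_1=\exp(LZ)j_0$.
\end{enumerate}
Here $L$ can be any sufficiently large number, and $j_0$ does not depend on $L$.
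\end{lem}

\begin{proof}
Let $\sigma_0:H\to G_0$ be the holonomy of a complete hyperbolic structure of finite area on the interior of $F$, normalized so that $\sigma_0(\gamma)=\exp Y$. The curves $\gamma_0,\gamma_1$ are oppositely oriented as boundary curves. So there is $\iota_1\in G_0\iota$ with $\sigma_0(\gamma')=\iota_1\exp(Y)\iota_1^{-1}$.

Remove from $\Pi$ the $H$-orbits of the horoball $\{u>h\}$ and of its image under $\iota_1$, where $h$ is so large that these horoballs have disjoint closures. We identify what remains with $\wt F$. Put $\wt K=\mathrm{pr}^{-1}(\wt F)$, and let $D$ be the inclusion.

To construct $j_0$, consider the smooth function $u\circ\mathrm{pr}$ on $X^*\sm\ell$. It is invariant under the flow of $Y$ and homogeneous under dilations. The half-space $\{\re z=0\}\cong\R^2\times[0,\infty)$ is a global cross-section of this flow. It meets $\ell$ only at the origin, and dilations act on it linearly with positive weights. Hence
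$$
V=\ell\cup\{u\circ\mathrm{pr}\le h\}
$$
meets the cross-section in a star-shaped half-ball. The dome of this half-ball corresponds under the flow to a fiber of $\mathrm{pr}$. We can therefore parametrize $V$ by a map $j_0(t,x)=\exp(tY)j_0(0,x)$ which takes each $\{t\}\times\Delta$ onto a fiber. We use $j_0$ and $\iota_1j_0$ to trivialize $K$ over $\gamma_0$ and $\gamma_1$.

Let $Q$ be a compact neighborhood of $j_0(\{0\}\times B)$, and let $L$ be as in Lemma \ref{escape} (1). Define $\rho_0|_H=\sigma_0$, $\rho_0(\beta)=\iota_1\exp(-LZ)$ and $j_1=\exp(LZ)j_0$. The tubes are disjoint by the choice of $L$, so (3) holds.

The commutator map of $G_0$ is a submersion at $(\sigma_0(\alpha),\sigma_0(\alpha'))$. So $\sigma_0$ extends to a continuous family $\sigma_s:H\to G_0$ with $\sigma_s(\gamma)=\exp Y_s$ and $\sigma_s(\gamma')=\iota_1\exp(Y_s)\iota_1^{-1}$. Extend $\sigma_s$ to a representation $\rho_s^l$ by
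$$
\rho_s^l(\beta)=\iota_1\exp(-lZ_s),
$$
and put $\rho_s=\rho_s^L$. This gives (1).

By Lemma \ref{escape} (2) and Proposition \ref{stable}, for small $s>0$ the representation $\rho_s$ has a tube system with tubes $\exp(tY_s)j_i(0,x)$. The representation $\rho_s^l$ is obtained from $\rho_s$ by bending with $\exp((l-L)Z_s)$, which moves the second tube to
$$
\exp(tY_s+lZ_s)\bigl(\exp(-LZ_s)\exp(LZ)\,j_0(0,x)\bigr).
$$
For small $s$ the point in brackets lies in $Q$. By Lemma \ref{escape} (1), this tube is disjoint from the first one for all $l\in[L,\nu(s)/2]$. So these $\rho_s^l$ are convex cocompact by Proposition \ref{glue}. For $l=\nu(s)/2$, the element $\rho_s^l(\beta)$ is a product of two elements of $G_0\iota$. Hence $\rho_s^l$ takes values in $G_0$ and is Fuchsian. This proves (2).
\end{proof}

If $\kappa=0$, we make an adjustment which is needed only in Section 6. The rotations about $\ell$ centralize $G_0$. We conjugate the family $\rho_s$ and the tube system by a quarter turn about $\ell$, so that $j_1$ is the translate of $j_0$ by $z\mapsto z+iL$. We take $L$ so large that
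\begin{equation}\label{apart}
\im z\ \text{ has disjoint ranges on the two tubes}\qquad(\kappa=0).
\end{equation}

\subsection{Turning the cusp into a screw motion}

\begin{lem}\label{screw}
In genus two there are $\delta>0$ and a continuous family of flexible representations $\rho_{\theta,s}$, $0\le\theta,s\le\delta$, such that:
\begin{enumerate}
\item $\rho_{\theta,s}(\gamma)=\exp\xi_{\theta,s}$;
\item $\rho_{\theta,s}\in\F$ for $s>0$;
\item $\rho_{\theta,0}$ has a tube system with tubes $\exp(t\xi_{\theta,0})j_i(0,x)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{escape} (2) and Proposition \ref{stable}, there are an open neighborhood $\U$ of $\rho_0$ and $\delta>0$ with the following property. Every $\rho\in\U$ with $\rho(\gamma)=\exp\xi_{\theta,s}$ and $\theta,s\le\delta$ has a tube system with tubes $\exp(t\xi_{\theta,s})j_i(0,x)$. By Proposition \ref{glue}, such a $\rho$ is convex cocompact if $s>0$.

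We next replace $\rho_0$ by a flexible representation. If $\kappa=1$, there is nothing to do. The group $\rho_0\langle\alpha,\alpha'\rangle$ is Zariski dense in $G_0$, and the centralizer of $G_0$ in $\PU(2,1)$ is discrete. We put $\rho_s'=\rho_s$.

If $\kappa=0$, fix a hyperbolic $3$-space containing $\Pi$. Multiply $\rho_s(\alpha')$ on the right by the rotation of this $3$-space through an angle $\phi$ about the axis of $\rho_s(\alpha)$, and leave the other generators unchanged. The commutator of the images of $\alpha$ and $\alpha'$ does not change, so this defines a representation. Fix a small $\phi_0>0$ and call the result for $\phi=\phi_0$ $\rho_s'$. For small $s$, the path $0\le\phi\le\phi_0$ stays in $\U$, and so $\rho_s'\in\F$ for $s>0$.

The representation $\rho_0'$ is flexible. Indeed, a one-parameter group centralizing $\rho_0'\langle\alpha,\alpha'\rangle$ centralizes the images of $\alpha$ and $\alpha'\alpha\alpha'^{-1}$. These have not changed, and they generate a Zariski dense subgroup of $G_0$. So the one-parameter group consists of rotations about $\Pi$. As $\rho_0'(\alpha')$ does not preserve $\Pi$, it is trivial.

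In both cases, take a neighborhood $\mathcal O\times(\text{ball})\subset\U$ of $\rho_0'$ as in Lemma \ref{flex}, consisting of flexible representations. Decrease $\delta$ so that $\exp\xi_{\theta,s}\in\mathcal O$ for $\theta,s\le\delta$. The set
$$
\{\exp\xi_{\theta,s}:0\le\theta\le\delta,\ 0<s\le\delta\}\times(\text{ball})
$$
is connected and lies in $\CC$. It contains $\rho_s'$ for small $s>0$, so it lies in $\F$. We obtain $\rho_{\theta,s}$ by fixing the second coordinate.
\end{proof}

For $\theta>0$, the field $\xi_{\theta,0}$ generates a screw motion about the vertical line $z=z_\theta$, where $z_\theta=-i/\theta$. Its speed along this line is $\sqrt\theta$ if $\kappa=0$ and $2/\theta$ if $\kappa=1$, and it preserves $|z-z_\theta|$. As $\theta\to0$, the function $|z-z_\theta|-1/\theta$ tends to $\im z$ locally uniformly. So by \eqref{apart}, after decreasing $\delta$, we may assume that for $0<\theta\le\delta$
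\begin{equation}\label{nested}
\text{the tubes of $\rho_{\theta,0}$ have disjoint $z$-projections}\qquad(\kappa=0).
\end{equation}
We take $0<c<1$ with $2\pi c\le\delta$ for both geometries.

\subsection{The linked and the unlinked representation}

Now let $1\le k\le c(g-1)$, and put $m=g-1$ and $\theta=2\pi k/m\le\delta$. Consider the $m$-fold cyclic cover of the genus two surface defined by $\gamma\mapsto1$ and $\beta,\alpha,\alpha'\mapsto0$ in $\Z/m\Z$. It has genus $g$, and we identify it with $S$. The preimage of the curve $\gamma$ is a single non-separating curve, and the one-holed torus carrying $\alpha,\alpha'$ lifts.

From now on $\gamma$, $F$, $H$ and $K$ refer to this cover. Thus the new $\gamma$ is the $m$-th power of the old one, while $\beta$ is unchanged. A tube system restricts to a tube system for the cover once $t$ is replaced by $mt$.

Conjugate the family $\rho_{\theta,s}$, with $\theta$ fixed, by a translation and a dilation, so that $m\xi_{\theta,0}$ becomes $Z-2\pi kJ$. Let $\rho^+$ be the restriction of the conjugate of $\rho_{\theta,0}$ to $\pi$. It is flexible, it satisfies $\rho^+(\gamma)=\exp Z$, and it has a tube system with tubes
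\begin{equation}\label{helix}
j_i^+(t,x)=\exp(tZ)\,R_{-2\pi kt}\,j_i^+(0,x).
\end{equation}
These tubes form a double helix.

\begin{lem}\label{dilation}
There are representations in $\F$, converging to $\rho^+$ as $s\to0$, which send $\gamma$ to $\exp\eta_{0,ms}$.
\end{lem}

\begin{proof}
In the new coordinates, the $z$-component of $m\xi_{\theta,s}$ is $(ms-2\pi ik)(z-z_s)$ with $z_s\to0$. Conjugation by a translation tending to the identity therefore turns $m\xi_{\theta,s}$ into $h_sZ-2\pi kJ+msE$, where $h_s\to1$. A further conjugation by a dilation tending to the identity makes $h_s=1$. Since $J$ commutes with $Z$ and $E$, the exponential of this field is $\exp(Z+msE)$. The corresponding conjugates of $\rho_{\theta,s}$, restricted to $\pi$, lie in $\F$ by Lemma \ref{screw} (2).
\end{proof}

By \eqref{helix}, both tubes lie in a region $\{|z|<r_0\}$. Let $Q^+$ be a compact neighborhood of $j_0^+([0,1]\times B)\cup j_1^+([0,1]\times B)$. Fix $w>2r_0$ so large that Lemma \ref{escape} (3) applies to $Q^+$. Put
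$$
T=\exp(wY),\qquad\rho^-=(\rho^+)^T.
$$
The representation $\rho^-$ is flexible, and it has a tube system on the same bundle $K$, with tubes
$$
j_0^-=j_0^+,\qquad j_1^-=Tj_1^+.
$$
These are disjoint because their $z$-projections are.

By Lemma \ref{flex} we can choose a continuous family $\rho^+_{\ep,s}$, for small $\ep,s\ge0$, with
$$
\rho^+_{0,0}=\rho^+,\qquad\rho^+_{\ep,s}(\gamma)=\exp\eta_{\ep,s}.
$$

\begin{prop}\label{fromF}
We have $\rho^+_{\ep,s}\in\F$ for all small $(\ep,s)\ne(0,0)$. Moreover, $\rho^-$ lies in the closure of $\F$.
\end{prop}

\begin{proof}
By Lemma \ref{escape} (3) and Propositions \ref{stable} and \ref{glue}, there are a product neighborhood $\mathcal O\times(\text{ball})$ of $\rho^+$ and $\delta'>0$ such that
$$
\{\exp\eta_{\ep,s}:(\ep,s)\in[0,\delta']^2\sm\{(0,0)\}\}\times(\text{ball})\subset\CC.
$$
This set is connected, and it meets $\F$ by Lemma \ref{dilation}. So it is contained in $\F$, which proves the first assertion.

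For large integers $n$, define $\ep_n$ by $\nu(\ep_n)=n$ and put $\rho_n=\rho^+_{\ep_n,0}$. Then $\rho_n\to\rho^+$, and $\rho_n(\gamma)^n\to T$ by \eqref{power}. Hence $\rho_n\circ\tau^n\to\rho^-$ by \eqref{twist}. Since $\F$ is invariant under automorphisms of $\pi$, each $\rho_n\circ\tau^n$ lies in $\F$.
\end{proof}

\subsection{The Euler number}

By Lemma \ref{flex} there is also a continuous family $\rho_s^-$ with $\rho^-_0=\rho^-$ and $\rho_s^-(\gamma)=\exp\eta_{0,s}$. We write $\rho_s^+=\rho^+_{0,s}$. By the last assertion of Lemma \ref{escape} (3) and Propositions \ref{stable} and \ref{glue}, the representations $\rho_s^-$ are convex cocompact for small $s>0$. They lie in a single component $\mathcal C$ of $\CC$, whose closure contains $\rho^-$.

\begin{prop}\label{euler}
For small $s>0$, the manifold $M_{\rho_s^-}$ is a disc bundle over $S$, and $|e(\rho_s^-)-e(\rho_s^+)|=2k$.
\end{prop}

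\begin{proof}
We first describe a family of model manifolds. Let $c_0,c_1$ be embeddings of $B$ onto round half-balls in the closed $3$-ball $B^3$, centered at antipodal points of $\bd B^3$. For integers $p_0,p_1$, embed two copies of $S^1\times B$ in $S^1\times B^3$ by letting the half-ball $c_i$ spin $p_i$ times about its own axis as $t$ goes once around $S^1$. Both spins are counted counterclockwise as seen from outside $B^3$. Let $M(p_0,p_1)$ be the result of gluing $K$ to the closure of the complement.

The closure of the complement of the two half-balls in $B^3$ is the product of an interval and a disc, and the gluing maps preserve fibers. So $M(p_0,p_1)$ is a disc bundle over $S$. Changing one $p_i$ by $1$ changes its Euler number by $\pm1$. A rigid rotation of $B^3$ about the common axis is counterclockwise at one pole and clockwise at the other, so $M(p_0+1,p_1-1)\cong M(p_0,p_1)$. Therefore
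\begin{equation}\label{model}
e(M(p_0,p_1))=e(M(0,0))\pm(p_0+p_1).
\end{equation}
By the disc theorem, any two disjoint embeddings of $B$ in $B^3$ with bases in $\bd B^3$ are isotopic to such a pair $c_0,c_1$ with suitable orientations. So the positions of the half-balls play no role.

We claim that $M_{\rho_s^+}\cong M(0,0)$ and $M_{\rho_s^-}\cong M(-k,-k)$ as oriented manifolds. By \eqref{model} this proves the proposition.

Let $\Sigma=\{v=0\}\subset X^*$, and identify $X^*/\langle\exp Z\rangle$ with $S^1\times\Sigma$ using the flow of $Z$. The tubes $j_i^\pm$ descend to embeddings into $S^1\times\Sigma$. Let $\Sigma_0\subset\Sigma$ be a compact rotation-invariant half-ball, so large that $S^1\times\Sigma_0$ contains these embeddings and the isotopies described below in its interior.

Put $a=\exp\eta_{0,s}$. The flow of $\eta_{0,s}=Z+sE$ consists of dilations about a point of the axis $z=0$. It commutes with the rotations $R_\phi$, and it has a rotation-invariant global cross-section in $\ov X\sm\mathrm{Fix}(a)$ which is a closed $3$-ball containing $\Sigma_0$. This identifies $W_a$ with $S^1\times B^3\supset S^1\times\Sigma_0$. In these coordinates, the tubes \eqref{newtube} of $\rho_s^\pm$ converge smoothly to $j_i^\pm$ as $s\to0$, so they are isotopic to $j_i^\pm$ for small $s$. By Proposition \ref{glue} and isotopy extension, $M_{\rho_s^\pm}$ is obtained by gluing $K$ to the complement of the tubes $j_i^\pm$ in $S^1\times B^3$.

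The half-space $\Sigma$ is a global cross-section of the flow of $Z-2\pi kJ$. Sliding each point $j_i^+(0,x)$ along this flow into $\Sigma$ changes $j_i^+$ by an isotopy of its parametrization. We may thus assume that
$$
j_i^+(t,x)=(t,\ R_{-2\pi kt}\,b_i(x)),
$$
where $b_0,b_1:B\to\Sigma\cap\{|z|<r_0\}$ are disjoint embeddings. The diffeomorphism $(t,p)\mapsto(t,R_{2\pi kt}\,p)$ of $S^1\times B^3$ makes both tubes independent of $t$. Hence $M_{\rho_s^+}\cong M(0,0)$.

Next, $T(z,v,u)=(z+w,\,v-2\kappa w\,\im z,\,u)$. Scaling the term $2\kappa w\,\im z$ down to zero is an isotopy which does not change $z$-projections, so it keeps the two tubes disjoint. We may thus assume that
$$
j_0^-(t,x)=(t,\ R_{-2\pi kt}\,b_0(x)),\qquad j_1^-(t,x)=(t,\ w+R_{-2\pi kt}\,b_1(x)).
$$
Now isotope each $b_i$ separately, inside $\Sigma\cap\{|z|<r_0\}$, to a round half-ball centered at the origin. Since $w>2r_0$, the tubes stay disjoint. At the end they are traced by two fixed half-balls, centered at $0$ and $w$, each of which spins $k$ times in the same direction. With $\bd B^3$ oriented like the $z$-plane, this gives $M_{\rho_s^-}\cong M(-k,-k)$.
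\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{fromF} we have $e(\rho_s^+)=e_\F$. So Proposition \ref{euler} gives (1) for the component $\mathcal C$. The representation $\rho^-$ lies in the closure of $\mathcal C$ by construction, and in the closure of $\F$ by Proposition \ref{fromF}. This gives (2).
\end{proof}

\section{Paths of discrete faithful representations}

We first record the obstruction mentioned in the introduction.

\begin{lem}\label{parity}
If $\rho,\rho'\in\CC$ lie in the same component of $\Hom(\pi,G)$, then $e(\rho)\equiv e(\rho')\pmod2$.
\end{lem}

\begin{proof}
For any representation $\rho$, an equivariant map $\wt S\to X$ pulls the tangent bundle of $X$ back to a vector bundle over $S$. As $X$ is contractible, the isomorphism class of this bundle is well defined and locally constant in $\rho$. If $\rho\in\CC$, the bundle is the pull-back of the tangent bundle of $M_\rho$. By Wu's formula, its second Stiefel--Whitney number is $e(\rho)$ modulo $2$.
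\end{proof}

\begin{proof}[Proof of Theorem \ref{path}]
Since $e_\F=0$, Lemma \ref{parity} shows that $e$ must be even. The case $e=0$ is trivial. Conjugation by a reflection of $X$ fixing $\Pi$ preserves $\F$ and changes the sign of the Euler number. So it is enough to join $\F$ to the component $\mathcal C$ constructed in Section 5, for each $k$ with $1\le k\le c(g-1)$. The family $\rho_s^-$ joins $\rho^-$ to $\mathcal C$. We have to find a path in $\F$ converging to $\rho^-$.

Write $\rho_\ep=\rho^+_{\ep,0}$ and $\eta_\ep=\eta_{\ep,0}$, and let $j_0^\ep,j_1^\ep$ be the tubes \eqref{newtube} of $\rho_\ep$. We claim that for small $\ep>0$ the maps $j_0^\ep$ and $\exp(l\eta_\ep)j_1^\ep$ have disjoint images for all $l\in\R$. Otherwise, by (T1), there are $\ep_n\to0$ and $l_n\in\R$ such that $\exp(l_n\eta_{\ep_n})$ takes a point of $j_1^{\ep_n}([0,1]\times B)$ to a point of $j_0^{\ep_n}([0,1]\times B)$. Since $\{\eta_{\ep,s}\}$ leaves $Q^+$ at $Z$, the sequence $l_n$ is bounded. In the limit, a vertical translate of the image of $j_1^+$ meets the image of $j_0^+$. This contradicts \eqref{nested}, and the claim follows.

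Consequently, for small $\ep>0$, bending $\rho_\ep$ by $\exp(l\eta_\ep)$ gives a representation with a tube system for every $l\in\R$. These representations are convex cocompact by Proposition \ref{glue}. They form a connected set containing $\rho_\ep$, so they lie in $\F$. Taking $l=\nu(\ep)$ and using \eqref{power}, we see that
$$
\ep\longmapsto(\rho_\ep)^{\exp(wY_\ep)}
$$
is a path in $\F$ which converges to $(\rho^+)^T=\rho^-$ as $\ep\to0$. Finally, $\rho^-$ is discrete and faithful because $\D$ is closed, and $\F$ is path connected. This completes the proof.
\end{proof}

\end{document}
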